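\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Gpr}{\mathcal{G}(p,r)}
\newcommand{\code}[1]{\langle #1\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\ac}{ac}

\begin{document}

\title{Definable trees over the $p$-adics\\ and finite $p$-groups of fixed coclass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the trees of bounded degree that are interpretable in $\Qq_p$. In any definable family of such trees, isomorphism is a definable equivalence relation, its classes are indexed by a Presburger set, and each tree is built by a bounded number of nested periodic constructions.

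We give two applications. We prove, for every prime $p$, Halupczok's conjecture on the trees of definable subsets of $\Zz_p^n$. We also show that for all $p$ and $r$ the entire graph of finite $p$-groups of coclass $r$ has a finite periodic description, which can be computed from $p$ and $r$.
\end{abstract}

\section{Introduction}

This paper is about trees interpretable in $\Qq_p$, and about two classification problems in which they occur, one in $p$-adic geometry and one in group theory. Let $D$ be a definable subset of $\Qq_p^N$ and let $(E_n)_{n\in\Nn}$ be a definable family of equivalence relations on $D$, each refining the one before. The classes form a forest. Hrushovski, Martin and Rideau \cite{HMR}, extending work of Denef \cite{Den}, proved that $\sum_n|D/E_n|t^n$ is rational when its coefficients are finite. Their theorem gives the number of vertices on each level. Our aim is to describe how the levels are joined.

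A \emph{definable forest} is a set $V$ interpretable in $\Qq_p$, with a definable partial order $\le$ and a definable \emph{level} function $\ell\colon V\to\Nn$, such that for each $v$ the function $\ell$ maps the ordered set $\{u:u\le v\}$ isomorphically onto an interval. If $u\le v$, we call $v$ a \emph{descendant} of $u$ at \emph{depth} $\ell(v)-\ell(u)$, and $u$ an \emph{ancestor} of $v$. The descendants of $u$ form a rooted tree $T_u$. Those at depth $1$ are the \emph{children} of $u$. The forest has \emph{bounded degree} if the number of children of a vertex is bounded. There may be infinitely many roots, so a definable family of trees is a definable forest.

The statement $T_u\cong T_v$ quantifies over arbitrary bijections. Our main theorem says that it is nevertheless first order, and that there are no $p$-adic moduli.

\begin{theorem}\label{thm:main}
Let $V$ be a definable forest of bounded degree. There is a definable map $\tau\colon V\to\Zz^k$ such that $T_u\cong T_v$ if and only if $\tau(u)=\tau(v)$.
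\end{theorem}

We also describe the trees. A set or map is \emph{Presburger} if it is definable in $(\Zz,+,<)$. Presburger maps are affine on the parts of a finite partition given by linear inequalities and congruences. Let $S\subseteq\Zz^k$ be a Presburger set and let $f_1,\dots,f_b$ be partial Presburger maps from $S$ to $S$. For $s\in S$, let $U(s)$ be the tree of all words $i_1\dots i_n$ for which $f_{i_n}\circ\dots\circ f_{i_1}(s)$ is defined. We call this element of $S$ the \emph{type} of the word. The data $(S,f_1,\dots,f_b)$ are a \emph{periodic presentation} if:
\begin{itemize}
\item[(P1)] the trees $U(s)$ are pairwise non-isomorphic;
\item[(P2)] the relation ``$U(s)$ has a vertex of type $s'$ at depth $n$'' is Presburger;
\item[(P3)] there is a Presburger partition $S=S_1\sqcup\dots\sqcup S_h$ such that, for $s\in S_j$, all the $f_i(s)$ lie in $S_1\cup\dots\cup S_j$, and those which lie in $S_j$ are equal.
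\end{itemize}
For $s\in S_j$, the tree $U(s)$ then has a trunk whose vertices at depth $n$ all have the same type $s(n)\in S_j$. The rest of $U(s)$ hangs from the trunk in trees from lower strata. By (P2), $s(n)$ is a Presburger function of $s$ and $n$. So the trunk has a bounded number of stretches, along each of which the branching is periodic and the types of the attached trees run through arithmetic progressions.

\begin{theorem}\label{thm:pres}
In Theorem~\ref{thm:main}, there is a periodic presentation on $S=\tau(V)$ such that $T_v\cong U(\tau(v))$ for all $v$. If $V$ is given by formulas without parameters, then $\tau$ and the presentation can be computed from them.
\end{theorem}

Our first application concerns the tree $T(X)$ of balls that meet a definable set $X\subseteq\Zz_p^n$. Halupczok \cite{Hal1} defined a combinatorial class of \emph{trees of level $d$} (see Definition~\ref{def:level}) and conjectured that $T(X)$ has level $\dim X$. This would account for the rationality of the Poincar\'e series of $X$ by the shape of the tree. He proved the conjecture for curves, for subsets of $\Zz_p^2$ and under smoothness assumptions. Later he proved it for all $p$ that are large with respect to a formula defining $X$ \cite{Hal2}.

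\begin{theorem}\label{thm:hal}
For every prime $p$ and every nonempty definable set $X\subseteq\Zz_p^n$, the tree $T(X)$ has level $\dim X$.
\end{theorem}

Our second application is to finite $p$-groups. A group of order $p^n$ and nilpotency class $c$ has \emph{coclass} $n-c$. The \emph{coclass graph} $\Gpr$ has a vertex for each isomorphism type of finite $p$-groups of coclass $r\geq1$. A group $H$ is a child of $G$ if $G$ is the quotient of $H$ by the last nontrivial term of its lower central series. Since the proof of the coclass conjectures by Leedham-Green and Shalev (see \cite{LGM,Sha}), a central problem has been to describe this infinite graph by a finite amount of data.

Newman and O'Brien \cite{NO} conjectured a periodicity for $p=2$. Du Sautoy \cite{dS}, using zeta functions, and Eick and Leedham-Green \cite{ELG}, using cohomology, proved that the branches along each infinite path of $\Gpr$ are eventually periodic once they are cut off at a fixed depth. This solves the problem for $p=2$ and for $(p,r)=(3,1)$, where the branches have bounded depth. In the other cases the depth is unbounded. A second periodicity has been found in parts of some of these graphs \cite{Die,ELNO}, and Eick, Leedham-Green, Newman and O'Brien \cite{ELNO} conjectured that every $\Gpr$ can be built from a finite subgraph by periodic patterns.

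\begin{theorem}\label{thm:coclass}
For every prime $p$ and every $r\ge1$, there are a periodic presentation and types $s_1,\dots,s_t$ such that
\[\Gpr\cong U(s_1)\sqcup\dots\sqcup U(s_t).\]
These data can be computed from $p$ and $r$.
\end{theorem}

No part of the graph is cut off here. The precise conjecture in \cite{ELNO}, known as Conjecture~W, also prescribes which patterns suffice. We do not prove that sharper statement, since our types may involve several integer parameters.

Here is the idea of the proof of Theorem~\ref{thm:main}. One can try to recognize $T_u$ by repeatedly refining a colouring of the vertices. Every round is definable, and the difficulty is that later rounds use ever more complicated formulas. We cover the set of parameters for the descendants of $u$ by pieces which are connected by analytic discs, and which are chosen before any colouring. Whatever colouring is given afterwards, it is constant on these pieces unless $u$ belongs to a family with fewer $p$-adic parameters. The pieces are indexed by integers, so Presburger arithmetic bounds the number of rounds needed outside that family. Induction on the number of $p$-adic parameters finishes the proof.

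Some of the ingredients have precedents. Working with simple subsets of equivalence classes, rather than with codes for them, is the approach of Cluckers' appendix to \cite{HMR}. Induction on the dimension of a bad locus is used in \cite{Hal2}, and analytic parametrizations close to Lemma~\ref{lem:onevar} appear in \cite{CCL}. Our rank is a variant of the Horton--Strahler number of a tree.

Sections~\ref{sec:prelim}--\ref{sec:class} are model-theoretic and contain the proofs of Theorems~\ref{thm:main} and~\ref{thm:pres}. Sections~\ref{sec:hal} and~\ref{sec:coclass} contain the two applications and are independent of each other.

\section{Definable sets and Presburger sets}\label{sec:prelim}

We regard $\Qq_p$ as a structure with a field sort and a value group sort $\Zz$. \emph{Definable} means definable with parameters. An \emph{interpretable} set is a quotient of a definable set by a definable equivalence relation. For $x\ne0$ and $N\ge1$, put
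\[\ac_N(x)=xp^{-\val x}\bmod p^N,\qquad \rv_N(x)=(\val x,\ac_N x),\]
and put $\rv_N(0)=(0,0)$. We view $\rv_N$ as a definable map to $\Zz^2$. We use the following standard facts.

\begin{itemize}
\item[(D1)] (Quantifier elimination \cite{Mac,Pas}.) A definable subset of $\Qq_p^d\times\Zz^k$ is given by a Presburger condition on the integer variables and on $\rv_N f_1(x),\dots,\rv_N f_s(x)$, for some $N$ and some polynomials $f_i$.
\item[(D2)] The field sort has definable Skolem functions \cite{vdD}.
\item[(D3)] Let $(Y_a)$ be a definable family of subsets of $\Zz^k$. There is a definable \emph{code} $\code{Y_a}\in\Zz^l$ which depends only on the set $Y_a$ and determines it by a Presburger formula.
\item[(D4)] Let $(g_\alpha)$ be a Presburger family of maps $\Zz\to\Zz^l$. There are $m\ge1$ and $H$ such that every $g_\alpha$ has at most $H$ breaks. Here a \emph{break} of $g$ is an integer $n$ with $g(n)\ne2g(n-m)-g(n-2m)$.
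\end{itemize}

For (D3), note that by (D1) the $Y_a$ belong to one Presburger family, and take the least parameter in a Presburger well-ordering. Fact (D4) holds because, for a suitable $m$, there is for each $\alpha$ a partition of $\Zz$ into boundedly many intervals on which $g_\alpha$ is affine on residue classes modulo $m$ (see \cite{Clu}).

For $\gamma\in\Zz^k$ write $p^\gamma=(p^{\gamma_1},\dots,p^{\gamma_k})$. The map $\gamma\mapsto p^\gamma$ is not definable, but it creates no new sets of integers. This goes back to Ax and Kochen \cite{AK}. We include a proof of the form that we need.

\begin{lemma}\label{lem:powers}
Let $Y\subseteq\Qq_p^e\times\Qq_p^k\times\Zz^l$ be definable. Then the sets $\{(\gamma,\theta):(a,p^\gamma,\theta)\in Y\}$, for $a\in\Qq_p^e$, belong to a single Presburger family.
\end{lemma}

\begin{proof}
Fix $N$ and integral linear forms $L_1,\dots,L_s$. By (D1) it is enough to show that the functions
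\[\gamma\mapsto\rv_N\Big(\sum_{j=1}^s a_jp^{L_j(\gamma)}\Big),\qquad a\in\Qq_p^s,\]
belong to one Presburger family. We use induction on $s$, so we may suppose that no $a_j$ is zero. Put $w_j=\val a_j+L_j(\gamma)$. Where some $w_j$ is smaller than all the others by at least $N$, the value of the function is $(w_j,\ac_Na_j)$. The rest of $\Zz^k$ is covered by the sets on which $w_j-w_i=c$, with $i\ne j$ and $0\le c<N$. On such a set,
\[a_ip^{L_i(\gamma)}+a_jp^{L_j(\gamma)}=\big(a_i+a_jp^{\,c+\val a_i-\val a_j}\big)p^{L_i(\gamma)},\]
so the sum has one term fewer.
\end{proof}

\section{Analytic discs in definable sets}\label{sec:discs}

Let $\Qq_p\langle z\rangle$ be the ring of power series whose coefficients tend to zero, with the Gauss norm $\|\cdot\|$. The \emph{Weierstrass degree} of a nonzero series is the largest index at which a coefficient attains the norm. It is additive in products. A \emph{disc} is a map $\Zz_p\to\Qq_p^d$ whose coordinates lie in $\Qq_p\langle z\rangle$.

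\begin{lemma}\label{lem:values}
Let $\mathcal H$ be a definable family of discs $\Zz_p\to\Qq_p$ and let $N\ge1$. There is a finite set $A\subseteq\Zz$ such that, for every $h\in\mathcal H$, either $\rv_N\circ h$ is constant or $h$ takes a value in $Ap^{\Zz}$.
\end{lemma}

\begin{proof}
We first show that the Weierstrass degree is bounded in any definable family of nonzero discs $g\colon\Zz_p\to\Qq_p$. The graph of $g$ has empty interior. So by (D1), $P(z,g(z))=0$ for some nonzero polynomial $P(z,y)$ of bounded degree. After dividing by a power of $y$, we may assume that $P(z,0)\ne0$. Then $g$ divides $P(z,0)$ in $\Qq_p\langle z\rangle$, and the bound follows.

Let $w$ bound the Weierstrass degrees of $h-h(0)$ and of $h'$ for all nonconstant $h\in\mathcal H$. Suppose that $\rv_N\circ h$ is not constant. Multiplying by a power of $p$, we may assume that $\|h-h(0)\|=1$. Then $|h(0)|<p^N$ and $\|h'\|\ge|w!|$.

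By Weierstrass preparation, $|h'(z)|=\|h'\|\,|W(z)|$ on $\Zz_p$ for a monic polynomial $W$ of degree $w'\le w$. The $w'$th finite difference of $W$ is $w'!$. Hence $|h'(z_0)|\ge|w!|^2$ for some $z_0\in\{0,\dots,w\}$. By Hensel's lemma, $h(\Zz_p)$ contains the ball $h(z_0)+p(w!)^4\Zz_p$. This ball lies in $p^{-N}\Zz_p$, so it contains $ap^{-N}$ for an integer $a$ with $0\le a<p^{N+1}(w!)^4$.
\end{proof}

The next proof uses a theorem of Dwork and Robba \cite[Theorem~3.1]{DR}. Let $P$ be a monic polynomial whose coefficients are analytic on an open ball of radius $\rho$ in $\Cc_p$, and suppose that its discriminant has no zero there. Then the roots of $P$ are analytic on the concentric open ball of radius $\varepsilon\rho$, where $\varepsilon\in(0,1]$ depends only on $p$ and $\deg P$.

\begin{lemma}\label{lem:onevar}
Let $(s_a)$ be a definable family of maps $\Zz_p\to\Qq_p^e$. There is a definable family of maps $\kappa_a\colon\Zz_p\to\Zz^k$ such that every nonempty fibre of $\kappa_a$ is either a point or a ball $x+t\Zz_p$ for which $z\mapsto s_a(x+tz)$ is a disc.
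\end{lemma}

\begin{proof}
We may treat the coordinates separately, so let $e=1$. By (D1), whether $(x,y)$ lies on the graph of $s_a$ depends only on the values $\rv_NF_i(x,y)$, for some nonzero polynomials $F_i$. Their number and degrees, and $N$, are bounded independently of $a$. Let $P$ be the product of their distinct irreducible factors. It vanishes on the graph, which has empty interior. Let $\Delta(x)\ne0$ be the product of the leading coefficient and the discriminant of $P$ with respect to $y$.

There is a nonempty list of boundedly many points $c_j\in\Zz_p$ such that
\[\rho(x):=\min_j|x-c_j|\le|x-\xi|\]
for all $x\in\Zz_p$ and all zeros $\xi\in\Cc_p$ of $\Delta$. Indeed, we can take $0$ and a point of $\Zz_p$ nearest to each $\xi$. This requirement is first order, by the theory of Newton polygons, so by (D2) the $c_j$ can be chosen definably in $a$. Choose $M$ with $p^{-M}<p^{-N}\varepsilon$ and put $\kappa_a(x)=(\rv_M(x-c_j))_j$.

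The fibre through $x$ is $\{x\}$ if $\rho(x)=0$. Otherwise it is the ball of radius $p^{-M}\rho(x)$ around $x$. In that case let $y(\cdot)$ be the analytic root of $P$, on the open ball of radius $\varepsilon\rho(x)$ in $\Cc_p$, which satisfies $y(x)=s_a(x)$. It is a simple root, so its Taylor coefficients lie in $\Qq_p$.

As $\Delta$ has no zero on this ball, one irreducible factor of $P$ vanishes identically along $y(\cdot)$ and the others vanish nowhere. So each $F_i(\cdot,y(\cdot))$ is either zero or nowhere zero. In both cases its $\rv_N$ is constant on the fibre. Hence $y(\cdot)=s_a$ on the fibre.
\end{proof}

Let $\Phi$ be a family of discs. A set $D$ is \emph{$\Phi$-connected} if any two of its points can be joined by a finite sequence of points in which consecutive terms lie on a disc from $\Phi$ with image in $D$. We allow $D$ to be empty.

\begin{proposition}\label{prop:pieces}
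Let $(D_a)$ be a definable family of subsets of $\Zz_p^d$, with parameters $a$ in the field sort. There are a definable family $\Phi$ of discs and a definable family of $\Phi$-connected sets $D_{a,u}\subseteq D_a$, $u\in\Qq_p^k$, such that
\[D_a=\bigcup_{\theta\in\Zz^k}D_{a,p^\theta}.\]
\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Write $x=(x_1,x')$. The induction hypothesis, applied to the fibres of $D_a$ over $x_1$, gives a family $\Phi'$ and sets $D'_{a,x_1,u}$. By (D2) there is a definable map $s_{a,u}(x_1)$ which picks a point of $D'_{a,x_1,u}$ when there is one, and is $0$ otherwise. Let $\chi_{a,u}(x_1)$ be $1$ in the first case and $0$ in the second. Apply Lemma~\ref{lem:onevar} to $(s_{a,u},\chi_{a,u})$ and put
\[D_{a,(u,u')}=\{(x_1,x'):\kappa_{a,u}(x_1)=\val u',\ x'\in D'_{a,x_1,u}\}.\]
These sets cover $D_a$ as required. Let $\Phi$ consist of the discs $z\mapsto(x_1,\varphi(z))$ with $\varphi\in\Phi'$, and the discs $z\mapsto(x_1+tz,s_{a,u}(x_1+tz))$ for which $x_1+t\Zz_p$ is a fibre of $\kappa_{a,u}$.

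A disc with values in $\{0,1\}$ is constant, so $\chi_{a,u}$ is constant on each fibre of $\kappa_{a,u}$. Therefore a nonempty set $D_{a,(u,u')}$ contains the graph of $s_{a,u}$ over the corresponding fibre. This graph is a point or the image of a disc in $\Phi$. Every point of $D_{a,(u,u')}$ is joined to it by discs on which $x_1$ is constant.
\end{proof}

\section{Classification of definable trees}\label{sec:class}

For the induction we need labels. In this section $V$ is a definable forest of bounded degree with a definable \emph{labelling} $\lambda\colon V\to\Zz^k$, and isomorphisms are required to preserve labels. We write $w|n$ for the ancestor of $w$ on level $n$.

\subsection{The rank of a tree}

\begin{definition}
Put $R_0=\emptyset$. Let $R_{h+1}$ be the set of $u\in V$ with the following property: whenever $w,w'\notin R_h$ are descendants of $u$ at the same depth, $T_w\cong T_{w'}$. We say that $V$ has \emph{finite rank} if $V=R_h$ for some $h$.
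\end{definition}

Each $R_h$ is closed under passing to descendants, so $R_h\subseteq R_{h+1}$. Whether $u\in R_h$ depends only on the isomorphism type of $T_u$.

\begin{lemma}\label{lem:rank}
For each $h$ the set $R_h$ is definable. There is a definable map $t_h\colon V\to\Zz^{k_h}$ which vanishes exactly outside $R_h$, and such that for $u,v\in R_h$ we have $t_h(u)=t_h(v)$ if and only if $T_u\cong T_v$.
\end{lemma}

\begin{proof}
Put $t_0=0$ and suppose that $t_h$ has been constructed. Let $e_h(w)$ consist of $\lambda(w)$, the number of children of $w$, and the sorted list of their $t_h$-values. Since the degree is bounded, $e_h$ is a definable map to a power of $\Zz$. Put
\[E_h(u)=\{(\ell(w)-\ell(u),\,e_h(w)):w\ge u,\ w\notin R_h\}.\]
This set is an invariant of $T_u$.

Suppose that $u,v\notin R_h$ and that $E_h(u)\cup E_h(v)$ is the graph of a partial function of the depth. Then we can build an isomorphism $T_u\to T_v$ level by level. Two matched vertices outside $R_h$ have the same $e_h$, so their children can be matched in a way that preserves $t_h$. Matched children in $R_h$ have isomorphic trees, and we continue with the others.

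It follows that $u\in R_{h+1}$ if and only if $E_h(u)$ is the graph of a partial function. It also follows that $E_h(u)$ determines $T_u$ for $u\in R_{h+1}\setminus R_h$. So we may put $t_{h+1}(u)=(1,t_h(u),\code{E_h(u)})$ on $R_{h+1}$, and $t_{h+1}=0$ elsewhere.
\end{proof}

\begin{remark}\label{rem:external}
Let $M$ be an elementary extension of $\Qq_p$ and let $u,v\in V(M)$. Suppose that there is a bijection between the descendants of $u$ and those of $v$ which preserves order, labels and depth. It need not be definable. By induction on $h$, it preserves $t_h$, hence $e_h$, hence $E_h$, hence $t_{h+1}$. In particular $t_h(u)=t_h(v)$ for all $h\in\Nn$.
\end{remark}

\subsection{Finiteness of the rank}

An interpretable set $V$ has \emph{span at most $d$} if there is a definable partial map $Q$ from some $\Zz_p^d\times\Qq_p^k$ to $V$ such that every element of $V$ has the form $Q(x,p^\gamma)$, with $x\in\Zz_p^d$ and $\gamma\in\Zz^k$. Only the empty set has span at most $-1$. Every interpretable set has finite span.

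\begin{proposition}\label{prop:key}
If $V$ has span at most $d$, where $d\ge0$, then $V\setminus R_h$ has span at most $d-1$ for some $h$.
\end{proposition}

\begin{proof}
Let $Q$ be as above, and let $a\mapsto b(a)$ be a definable surjection from a definable subset of some $\Qq_p^e$ onto $V$.

\medskip\noindent\emph{Step 1: the choice of $h$.} Put
\[D_{a,z}=\{x\in\Zz_p^d:Q(x,z)\text{ is defined and }Q(x,z)\ge b(a)\}.\]
Proposition~\ref{prop:pieces} gives a family $\Phi$ and $\Phi$-connected sets $D_{a,z,u}$. For $w\ge b(a)$, put
\[\Sigma_a(w)=\{(\gamma,\theta):Q(x,p^\gamma)\ge w\text{ for some }x\in D_{a,p^\gamma,p^\theta}\}.\]
This set is nonempty, because $w$ itself has the form $Q(x,p^\gamma)$. By Lemma~\ref{lem:powers}, the sets
\[\{(n,\gamma,\theta):\ell(b(a))\le n\le\ell(w),\ (\gamma,\theta)\in\Sigma_a(w|n)\}\]
belong to one Presburger family as $a$ and $w$ vary. Let $g_{a,w}(n)$, for $n\in\Zz$, be the code of the fibre over $n$. The maps $g_{a,w}$ belong to one Presburger family. Take $m$ and $H$ from (D4), so that each of them has at most $H$ breaks. Put $h=H+1$.

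\medskip\noindent\emph{Step 2: the special vertices.} Let $c=(e_0,\dots,e_H)$, with the $e_j$ as in the proof of Lemma~\ref{lem:rank}. By (D1) there are $N$ and polynomials $F_1,\dots,F_s$ such that $c(Q(x,z)|n)$ depends only on $n$ and on the values $\rv_NF_i(x,z)$. Apply Lemma~\ref{lem:values} to the discs $F_i(\varphi(\cdot),z)$, with $\varphi\in\Phi$ and $z\in\Qq_p^k$, to obtain a finite set $A$.

Call a pair $(x,\gamma)$ \emph{special} if, for some $i$, the polynomial $F_i(\cdot,p^\gamma)$ is nonconstant and $F_i(x,p^\gamma)\in Ap^\Zz$. Call a vertex \emph{special} if it is an ancestor of $Q(x,p^\gamma)$ for a special pair.

If $d=0$, nothing is special. Suppose that $d>0$ and that $(x,\gamma)$ is special. Then $x$ is a zero of a nonzero polynomial $F=F_i(\cdot,p^\gamma)-a_0p^\delta$, with $a_0\in A$ and $\delta\in\Zz$. Let $j$ be least such that $F(x_1,\dots,x_j,X_{j+1},\dots,X_d)$ is the zero polynomial. Given $F$ and $x_1,\dots,x_{j-1}$, there are at most $\deg F$ possibilities for $x_j$. By (D2), $x_j$ is the value of one of finitely many definable functions of $p^\gamma$, $p^\delta$ and the other coordinates of $x$.

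The finitely many choices made here, and the level of the ancestor, can be recorded as exponents of further powers of $p$. Hence every definable set of special vertices has span at most $d-1$. It remains to show that every vertex which is not special lies in $R_h$.

\medskip\noindent\emph{Step 3: the pieces separate colours.} Fix a vertex $b=b(a)$ which is not special. We claim that, for descendants $w,w'$ of $b$ on the same level $n$,
\begin{equation}\label{eqn:separate}
c(w)\ne c(w')\quad\Longrightarrow\quad g_{a,w}(n)\ne g_{a,w'}(n).
\end{equation}
Suppose that the codes are equal. Then $\Sigma_a(w)=\Sigma_a(w')$. Choose $(\gamma,\theta)$ in this set. There are $x,x'\in D_{a,p^\gamma,p^\theta}$ with $Q(x,p^\gamma)\ge w$ and $Q(x',p^\gamma)\ge w'$.

Since $b$ is not special, no point $y$ of $D_{a,p^\gamma,p^\theta}$ gives a special pair $(y,\gamma)$. By the choice of $A$, each $\rv_NF_i(\cdot,p^\gamma)$ is constant along every disc of $\Phi$ in this set. The set is $\Phi$-connected, so these functions agree at $x$ and $x'$. Thus $c(w)=c(w')$, which proves the claim.

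\medskip\noindent\emph{Step 4: counting breaks.} For $w\ge b$, let $\beta(w)$ be the number of breaks $n\le\ell(w)$ of $g_{a,w}$. We show by induction on $j\le H+1$ that
\begin{equation}\label{eqn:breaks}
w\ge b,\ w\notin R_j\quad\Longrightarrow\quad\beta(w)+j\le H.
\end{equation}
For $j=0$ this is the choice of $H$. Suppose that $w\notin R_{j+1}$, where $j\le H$. By the proof of Lemma~\ref{lem:rank}, there are descendants $w',w''\notin R_j$ of $w$, on the same level $n$, with $e_j(w')\ne e_j(w'')$.

The maps $g_{a,w'}$ and $g_{a,w''}$ agree with $g_{a,w}$ at all integers up to $\ell(w)$. By (\ref{eqn:separate}), they differ at $n$. The first integer at which they differ lies in $(\ell(w),n]$, and it is a break of at least one of them, say of $g_{a,w'}$. So $\beta(w')\ge\beta(w)+1$, and the induction hypothesis for $w'$ gives (\ref{eqn:breaks}) for $w$.

Taking $w=b$ and $j=H+1$, we conclude that $b\in R_h$.
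\end{proof}

\begin{theorem}\label{thm:rank}
Every labelled definable forest of bounded degree has finite rank.
\end{theorem}

\begin{proof}
We use induction on the span, the empty forest being trivial. Take $h$ from Proposition~\ref{prop:key}. The set $V'=V\setminus R_h$ is closed under passing to ancestors. With the labelling $e_h$, it is a definable forest of bounded degree and smaller span. Denote its trees and rank sets by $T'_u$ and $R'_j$.

The label $e_h(w)$ records $\lambda(w)$ and the isomorphism types of the trees removed from the children of $w$. So for $u,v\in V'$ we have $T_u\cong T_v$ if and only if $T'_u\cong T'_v$. By induction on $j$, it follows that $R_{h+j}=R_h\cup R'_j$. As $V'$ has finite rank, so does $V$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:pres}]
Give $V$ a constant labelling and choose $h$ with $V=R_h$. By Lemma~\ref{lem:rank}, the map $\tau=t_h$ satisfies Theorem~\ref{thm:main}.

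Put $S=\tau(V)$. Let $f_i(\tau(v))$ be the $i$th entry, if there is one, in the sorted list of $\tau$-values of the children of $v$. This is well defined, and $T_v\cong U(\tau(v))$, which gives (P1). The set $S$, the maps $f_i$ and the relation in (P2) are definable and involve only the sort $\Zz$, so they are Presburger by (D1). The sets $S_j=\tau(R_j\setminus R_{j-1})$ satisfy (P3).

The theory of $\Qq_p$ is decidable \cite{AK}. If $V$ is given without parameters, we can therefore construct formulas for $t_0,t_1,\dots$, finding the codes by search, until the sentence $V=R_h$ holds. A further search finds Presburger formulas for the presentation.
\end{proof}

\begin{remark}
Local finiteness cannot replace bounded degree in Theorem~\ref{thm:main}. The stars with leaf sets $\Zz_p/p^a\Zz_p$ and $\{1,\dots,b\}$ form a definable forest. Two of them are isomorphic when $b=p^a$, and this relation is not Presburger.
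\end{remark}

\begin{example}
The similarity classes of $n\times n$ matrices over the rings $\Zz/p^k\Zz$ form a definable tree of bounded degree. For $n=3$ its branching is governed by the finitely many \emph{shadows} of \cite{AKOV}. Zordan \cite{Zor} showed that a lifting property behind that description fails for $\mathfrak{sl}_4$. By Theorem~\ref{thm:pres}, for every $n$ there is a tuple of integer invariants which determines all further branching.
\end{example}

\section{Trees of definable sets}\label{sec:hal}

A \emph{ball} of depth $k$ in $\Zz_p^n$ is a coset of $p^k\Zz_p^n$. For a ball $B$, let $T_B(X)$ be the tree of balls contained in $B$ that meet $X$, and put $T(X)=T_{\Zz_p^n}(X)$. The vertices of a product of rooted trees are the pairs of vertices of equal depth, so that $T(X\times Y)=T(X)\times T(Y)$. The following is the definition of \cite{Hal1}, stated for families.

\begin{definition}\label{def:level}
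A family $(T_s)_{s\in S}$ of rooted trees, indexed by a Presburger set, has \emph{level $d$} if it is built as follows over each part of a finite Presburger partition of $S$.

Take a fixed finite rooted tree. Replace each edge by a path whose length is an affine function of $s$, or, if the edge ends in a leaf, possibly by an infinite ray. The result is the \emph{skeleton}. As $s$ varies, its vertices $w$ form a Presburger set. Partition this set into finitely many Presburger parts. On each part, either attach nothing at $w$, or attach a fixed finite rooted tree with a tree $T(\Zz_p)\times T'_w$ at each leaf. For each leaf, the family $(T'_w)$ must have level $d-1$. If $d=0$, nothing is attached.
\end{definition}

A single tree is a family indexed by a point. Families of level $d$ are preserved by pulling back along Presburger maps.

We use one result on stratifications. Let $(K,\omega)$ be a henselian valued field of residue characteristic zero, and give $K^n$ the minimum of the valuations of the coordinates. A \emph{risometry} is a bijection $\psi$ such that
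\[\omega\big(\psi(x)-\psi(y)-(x-y)\big)>\omega(x-y)\qquad(x\ne y).\]
Let $F_1,\dots,F_s$ be polynomials over $K$, and let $\chi(x)$ be the tuple of classes of the $F_j(x)$ in $K/(1+\mathfrak m_\omega)$, where $\mathfrak m_\omega$ is the maximal ideal. Halupczok's theorem on t-stratifications \cite[Theorem~1.1 and Sections~3--4]{Hal2} gives the following.

\begin{itemize}
\item[(T)] There is a finite set $C_0\subseteq K^n$ such that, for every $\omega$-ball $\widetilde B$ disjoint from $C_0$, there are a line $Ku$ and a risometry $\psi\colon\widetilde B\to\widetilde B$ for which $\chi\circ\psi$ is invariant on $\widetilde B$ under translation along $Ku$. For any $i$ with $\omega(u_i)=\omega(u)$, one can choose $\psi$ to preserve the $i$th coordinate.
\end{itemize}

It is a standard device to apply such results to the coarsened valuation on an ultrapower of $\Qq_p$. The resulting map $\psi$ need not be definable in the ultrapower, so its existence does not transfer to $\Qq_p$. Theorem~\ref{thm:rank} removes this obstacle.

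Let $X\subseteq\Zz_p^n$ be definable of dimension at most $d$. Call a ball $B$ that meets $X$ \emph{good} if there is a hyperplane $P=\{x_i=c\}$ meeting $B$ such that
\begin{equation}\label{eqn:good}
\dim(X\cap B\cap P)<d\quad\text{and}\quad T_B(X)\cong T(\Zz_p)\times T_{B\cap P}(X\cap P).
\end{equation}
Call it \emph{bad} otherwise.

\begin{proposition}\label{prop:good}
Let $(X_a)$ be a definable family of subsets of $\Zz_p^n$ of dimension at most $d$. There is $N$ such that, for each $a$, there is a set $C_a\subseteq\Zz_p^n$ of at most $N$ points with the following property. If $B$ is a bad ball for $X_a$ of depth at least $N$, then the ancestor of $B$ at distance $N$ meets $C_a$.
\end{proposition}

\begin{proof}
The trees on both sides of (\ref{eqn:good}), for all $a$, $B$ and $P$, form a definable forest of bounded degree. By Theorem~\ref{thm:rank}, isomorphism in this forest is equality of $t_h$-values for a fixed $h$. So being good is a definable condition, and for each $N$ the assertion is a first-order property of $a$. The assertion becomes weaker as $N$ grows.

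Suppose that no $N$ works. In a nonprincipal ultrapower $M$ of $\Qq_p$ over $\Nn$, there is then a parameter $a$ for which the assertion fails for every $N\in\Nn$. Write $X=X_a(M)$ and let $\mathcal O$ be the valuation ring of $M$. The valuation $\omega$ with ring $\mathcal O[1/p]$ is henselian of residue characteristic zero. By (D1), $X$ is a union of fibres of a map $\chi$ as above. Let $C_0$ be given by (T).

By saturation there is a bad ball $B$, of nonstandard depth, all of whose ancestors at finite distance miss $C_0\cap\mathcal O^n$. The union of these ancestors is an $\omega$-ball $\widetilde B\subseteq\mathcal O^n$ disjoint from $C_0$. Take $u$ as in (T), and scale it so that $u\in\mathcal O^n$ and $u_i=1$ for some $i$. Take $\psi$ as in (T), preserving the $i$th coordinate. Choose $P=\{x_i=c\}$ meeting $B$ with $\dim(X\cap P)<d$; this excludes only finitely many $c$.

A risometry for $\omega$ is an isometry for $\val$. So $\psi^{-1}(B)$ is a ball of the same depth as $B$, and in this ball the set $\psi^{-1}(X\cap B)$ is invariant under translation along $u$. Therefore
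\[x\longmapsto\Big(x_i,\ \psi\big(\psi^{-1}(x)-(x_i-c)u\big)\Big)\]
is an isometry from $X\cap B$ onto $B_i\times(X\cap B\cap P)$, where $B_i$ is the $i$th projection of $B$. It induces a bijection between the two trees in (\ref{eqn:good}), as interpreted in $M$, which preserves order and depth. By Remark~\ref{rem:external}, their roots have the same $t_h$-value. So $B$ is good, a contradiction.
\end{proof}

Theorem~\ref{thm:hal} is the case of a single set in the next result.

\begin{theorem}
Let $(X_a)$ be a definable family of nonempty subsets of $\Zz_p^n$ of dimension at most $d$, with parameters in the field sort. There are a family $(T_s)_{s\in S}$ of level $d$ and a definable map $\sigma$ with values in $S$ such that $T(X_a)\cong T_{\sigma(a)}$ for all $a$.
\end{theorem}

\begin{proof}
We use induction on $d$. Take $N$ and $C_a$ from Proposition~\ref{prop:good}, and add $0$ to $C_a$. By (D2) we may suppose that $C_a$ is listed by definable functions $c_j(a)$. Let the skeleton consist of the vertices of $T(X_a)$ that meet $C_a$. It is a union of boundedly many paths from the root. So it has one of finitely many shapes, and its edge lengths are definable functions of $a$.

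Consider a skeleton vertex $c_j(a)+p^k\Zz_p^n$, and the part of $T(X_a)$ which leaves the skeleton there. Its first $N+1$ levels form one of finitely many finite trees. As $T(X_a)$ has no leaves, this finite tree is either trivial or has all its leaves at depth $N+1$. Each leaf $B$ is specified definably by $a$, $j$, $k$ and the residue of $(x-c_j(a))/p^k$ modulo $p^{N+1}$, for $x\in B$.

By Proposition~\ref{prop:good}, every such $B$ is good. If $d=0$ there are no good balls, so $T(X_a)$ is its skeleton. If $d>0$, the slices in (\ref{eqn:good}), rescaled into $\Zz_p^{n-1}$, form a definable family of dimension at most $d-1$. The induction hypothesis gives a family $(T'_{s'})$ of level $d-1$ and a definable map $\sigma'$ for these slices. To each $B$ we assign the least value $s'$ of $\sigma'$, in a Presburger well-ordering, on the slices that satisfy (\ref{eqn:good}). This assignment is definable, and $T_B(X_a)\cong T(\Zz_p)\times T'_{s'}$.

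Let $\sigma(a)$ consist of the shape of the skeleton, its edge lengths, and the code of the function which sends $(j,k)$ to the finite tree and the indices $s'$ at its leaves. By (D3), all these data are Presburger functions of $(\sigma(a),j,k)$. They define a family of level $d$ on the image of $\sigma$.
\end{proof}

\section{Coclass graphs}\label{sec:coclass}

Fix $p$ and $r\ge1$. Write $\gamma_i(G)$ for the terms of the lower central series of $G$, and $G^p$ for the subgroup generated by $p$th powers. We use the structure theorems of Shalev \cite{Sha}; see also \cite[Chapter~6]{LGM}. There are computable integers $e$ and $m\ge2$, depending only on $p$ and $r$, such that the following hold for every finite $p$-group $G$ of coclass $r$.
\begin{itemize}
\item[(C1)] $G$ has a normal subgroup of index at most $p^e$ and class at most $2$, which is abelian if $p=2$.
\item[(C2)] If $|G|\ge p^m$, there is $d$ with $1\le d\le m$ such that $|\gamma_i(G):\gamma_{i+1}(G)|\le p$ and $\gamma_i(G)^p=\gamma_{i+d}(G)$ for all $i\ge m$.
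\end{itemize}
Du Sautoy \cite{dS} used the coclass theorems to parametrize these groups in the analytic language. We need the language of valued fields. For this we adapt the treatment of $p$-groups of bounded class in \cite[Section~7]{HMR}.

\begin{proposition}\label{prop:interp}
With level function $\log_p|G|$, the graph $\Gpr$ is a definable forest of bounded degree. It is given by formulas without parameters which can be computed from $p$ and $r$. Its roots have order less than $p^{m+r}$.
\end{proposition}

\begin{proof}
\emph{A group with all the required quotients.} In the free group of rank $r+1$, let $W$ be the intersection of the kernels of all homomorphisms to $p$-groups of order at most $p^e$. It is fully invariant and has $p$-power index. Let $F$ be the pro-$p$ completion of the quotient of the free group by $\gamma_3(W)$, and let $L\le F$ be the completion of $W/\gamma_3(W)$.

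A group of coclass $r$ has abelianization of order at most $p^{r+1}$, so it is generated by $r+1$ elements. By (C1), every generating $(r+1)$-tuple defines an epimorphism from $F$. If $p=2$, the image of $L$ is abelian. We increase $m$ so that $\gamma_m(F)\le L$.

The group $L$ is a free nilpotent pro-$p$ group of class $2$. Mal'cev coordinates identify it with a power of $\Zz_p$. In these coordinates, multiplication, the power map $L\times\Zz_p\to L$ and conjugation by fixed coset representatives are polynomial maps, with computable rational coefficients. Thus $F$ is a definable group.

The open subgroups $K$ of $F$ form a definable family. Indeed, $K\cap L$ is given by a good basis \cite[Section~2]{GSS}, and $K$ is a union of at most $|F:L|$ of its cosets. The integer $\log_p|F:K|$ is a definable function of these data. The subgroup generated by $K$ and a definable set is the least member of the family containing both, so it is uniformly definable.

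Every $(r+1)$-tuple in $F$ is the image of the generators under a unique continuous endomorphism. These endomorphisms form a definable family, since they preserve $L$, and the Mal'cev basis and coset representatives are fixed words in the generators. For open normal subgroups $K$ and $K'$, the group $F/K$ is a quotient of $F/K'$ if and only if some endomorphism $\psi$ satisfies $\psi(K')\le K$ and $\psi(F)K=F$. So this relation is definable, and hence so is isomorphism.

\medskip\noindent\emph{The coclass condition.} Let $K$ be open and normal, and let $1\le d\le m$. For $i<m+d$, put $K_i=\gamma_i(F)K$. For $m\le i<m+d$ and $j\ge1$, put
\[K_{i+jd}=\big\langle K,\ x^u:x\in K_i\cap L,\ u\in p^j\Zz_p\big\rangle.\]
For each $d$, the subgroup $K_i$ is definable uniformly in $K$ and $i$. Suppose that $G=F/K$ has order $p^n$ with $n\ge m+r$. We claim that $G$ has coclass $r$ if and only if, for some $d$,
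\[K_{i+1}=[K_i,F]K\ \text{ for all }i\ge1,\qquad K_{n-r}\ne K=K_{n-r+1}.\]
These conditions say that $(K_i/K)$ is the lower central series and that the class is $n-r$, so they are sufficient.

Conversely, suppose that $G$ has coclass $r$, and take $d$ from (C2). For $i\ge m$, the group $\gamma_i(G)$ lies in the image of $L$. So either it is abelian, or it has class $2$ and $p$ is odd. In both cases its $p^j$th powers form a subgroup, and by (C2) this subgroup is $\gamma_{i+jd}(G)$. The claim follows. For the finitely many smaller orders the class is bounded, and the coclass condition is directly definable. So the vertex set of $\Gpr$ is interpretable.

\medskip\noindent\emph{The order.} Suppose that $H$ and $G=H/J$ both have coclass $r$, and let $c$ be the class of $G$. Then $\gamma_{c+1}(H)\le J$. The class of $H$ is $c+\log_p|J|$, so $J=\gamma_{c+1}(H)$ and all later nontrivial lower central factors have order $p$. Thus the ancestors of $H$ are exactly its quotients of coclass $r$, and the ancestor relation is definable.

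\medskip\noindent\emph{The degree and the roots.} Let $H$ be a child of $G=F/K$. The kernel of $H\to G$ lies in $[H,H]$, so a lift of the generating tuple of $G$ generates $H$. Hence $H\cong F/K'$ for a subgroup $K'$ of index $p$ in $K$. The open subgroups of $F$ have boundedly many generators, so the number of such $K'$ is bounded.

Finally, if $|G|\ge p^{m+r}$, then $G$ has class at least $m$. By (C2), the last nontrivial term of its lower central series has order $p$, so $G$ has a parent in $\Gpr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coclass}]
Apply Theorem~\ref{thm:pres} to the forest of Proposition~\ref{prop:interp}. Let $s_1,\dots,s_t$ be the values of $\tau$ on its finitely many roots. They can be computed because the theory of $\Qq_p$ is decidable.
\end{proof}

The type $\tau(G)$ is a definable function of the group $G$. So the presentation can be combined with the counting theorem from which we started.

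\begin{corollary}
Fix $p$ and $r$, and let $G$ run over the vertices of $\Gpr$.
\begin{enumerate}
\item The number of isomorphism types of trees $T_G$ with $|G|=p^n$ is a quasi-polynomial in $n$ for large $n$.
\item One can take $\tau$ with values in $\Nn^k$, and then $\sum_Gx^{\log_p|G|}y^{\tau(G)}$ is a rational function of $x,y_1,\dots,y_k$.
\item It is decidable whether two given groups of coclass $r$ have isomorphic trees of descendants.
\end{enumerate}
\end{corollary}

\begin{proof}
The set of pairs $(\log_p|G|,\tau(G))$ is Presburger and has finite fibres over its first coordinate, so (1) follows from \cite{Woo}. For (2), compose $\tau$ with a Presburger injection $\Zz^k\to\Nn^k$. The coefficients of the series then count the classes in a definable family of equivalence relations, and \cite[Theorem~6.1]{HMR} applies. For (3), write the two groups as quotients of $F$ and compare the values of $\tau$.
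\end{proof}

\begin{thebibliography}{99}

\bibitem{AKOV} N.~Avni, B.~Klopsch, U.~Onn and C.~Voll, \emph{Similarity classes of integral $p$-adic matrices and representation zeta functions of groups of type $A_2$}, Proc. Lond. Math. Soc. \textbf{112} (2016).

\bibitem{AK} J.~Ax and S.~Kochen, \emph{Diophantine problems over local fields III: decidable fields}, Ann. of Math. \textbf{83} (1966).

\bibitem{Clu} R.~Cluckers, \emph{Presburger sets and $p$-minimal fields}, J. Symbolic Logic \textbf{68} (2003).

\bibitem{CCL} R.~Cluckers, G.~Comte and F.~Loeser, \emph{Non-Archimedean Yomdin--Gromov parametrizations and points of bounded height}, Forum Math. Pi \textbf{3} (2015).

\bibitem{Den} J.~Denef, \emph{The rationality of the Poincar\'e series associated to the $p$-adic points on a variety}, Invent. Math. \textbf{77} (1984).

\bibitem{Die} H.~Dietrich, \emph{A new periodic pattern in the graph of $p$-groups of maximal class}, Bull. Lond. Math. Soc. \textbf{42} (2010).

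\bibitem{vdD} L.~van den Dries, \emph{Algebraic theories with definable Skolem functions}, J. Symbolic Logic \textbf{49} (1984).

\bibitem{dS} M.~du Sautoy, \emph{Counting $p$-groups and nilpotent groups}, Publ. Math. IH\'ES \textbf{92} (2000).

\bibitem{DR} B.~Dwork and P.~Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. \textbf{256} (1979).

\bibitem{ELG} B.~Eick and C.~R. Leedham-Green, \emph{On the classification of prime-power groups by coclass}, Bull. Lond. Math. Soc. \textbf{40} (2008).

\bibitem{ELNO} B.~Eick, C.~R. Leedham-Green, M.~F. Newman and E.~A. O'Brien, \emph{On the classification of groups of prime-power order by coclass: the $3$-groups of coclass $2$}, Internat. J. Algebra Comput. \textbf{23} (2013).

\bibitem{GSS} F.~J. Grunewald, D.~Segal and G.~C. Smith, \emph{Subgroups of finite index in nilpotent groups}, Invent. Math. \textbf{93} (1988).

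\bibitem{Hal1} I.~Halupczok, \emph{Trees of definable sets over the $p$-adics}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem{Hal2} I.~Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. Lond. Math. Soc. \textbf{109} (2014).

\bibitem{HMR} E.~Hrushovski, B.~Martin and S.~Rideau, with an appendix by R.~Cluckers, \emph{Definable equivalence relations and zeta functions of groups}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem{LGM} C.~R. Leedham-Green and S.~McKay, \emph{The structure of groups of prime power order}, Oxford University Press, 2002.

\bibitem{Mac} A.~Macintyre, \emph{On definable subsets of $p$-adic fields}, J. Symbolic Logic \textbf{41} (1976).

\bibitem{NO} M.~F. Newman and E.~A. O'Brien, \emph{Classifying $2$-groups by coclass}, Trans. Amer. Math. Soc. \textbf{351} (1999).

\bibitem{Pas} J.~Pas, \emph{Cell decomposition and local zeta functions in a tower of unramified extensions of a $p$-adic field}, Proc. Lond. Math. Soc. \textbf{60} (1990).

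\bibitem{Sha} A.~Shalev, \emph{The structure of finite $p$-groups: effective proof of the coclass conjectures}, Invent. Math. \textbf{115} (1994).

\bibitem{Woo} K.~Woods, \emph{Presburger arithmetic, rational generating functions, and quasi-polynomials}, J. Symbolic Logic \textbf{80} (2015).

\bibitem{Zor} M.~Zordan, \emph{Poincar\'e series of Lie lattices and representation zeta functions of arithmetic groups}, arXiv:1704.04165.

\end{thebibliography}

\end{document}
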